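\documentclass{amsart}
\usepackage{amssymb}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\GR{\mathcal G}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\lgg{\mathfrak g}
\newcommand\CI{C^{\infty}}
\newcommand\CIc{C^{\infty}_{c}}
\newcommand\pa{\partial}
\newcommand\htop{h_{\mathrm{top}}}
\newcommand\ind{\operatorname{ind}}
\newcommand\supp{\operatorname{supp}}
\newcommand\vol{\operatorname{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Entropy and spectrally invariant algebras]{Entropy, spectrally
invariant algebras, and index cocycles for solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a group of polynomial growth act smoothly on a closed oriented
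manifold. We prove that Connes' transverse fundamental cocycle extends to
some Fr\'echet subalgebra of the crossed product that is closed under
holomorphic functional calculus if, and only if, every element of the group
has zero topological entropy. If some element has a transverse homoclinic
point, then no cyclic cocycle of any degree on any such algebra detects the
Bott class, and no finitely summable Fredholm module does. The same
mechanism shows that the fundamental class of a lattice in $\mathrm{Sol}$ is
not extendable in the sense of Connes and Moscovici. In the positive
direction, we construct spectrally invariant convolution algebras for all
bundles of solvable Lie groups of the form $V\rtimes\RR^k$, and we express
the Chern character of Nistor's equivariant family index by explicit cyclic
cocycles on them.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

On many non-compact manifolds, the Fredholm property of an elliptic operator
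is decided by model operators that are invariant under a bundle $\GR\to B$
of Lie groups. These groups are often solvable without being abelian. For an
asymptotically hyperbolic metric, for instance, they are $\RR^m\rtimes\RR$.
Nistor \cite{Nistor} attached to an invariant elliptic family an index in
$K_0(C^*(\GR))$ and computed its Chern character. He obtained local formulae
only for abelian fibers. As he explains, what was missing in the other cases
was a suitable convolution algebra closed under holomorphic functional
calculus.

This difficulty runs through all of higher index theory. The index lies in
the $K$-theory of a $C^*$-algebra, while the cyclic cocycle that should
measure it is defined on compactly supported kernels. One would like to
extend the cocycle to a \emph{smooth subalgebra}, that is, to a Fr\'echet
algebra that lies between the two and is closed under inversion. The basic
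example is the transverse fundamental cocycle
\begin{equation}\label{eq.tau}
 \tau(a^0,\dots,a^d)=\int_M (a^0\,da^1\cdots da^d)(e)
\end{equation}
of a group $H$ acting on a closed oriented $d$-manifold $M$.

Connes \cite{ConnesTFC} showed that $\tau$ extends if the action preserves
a Riemannian metric. For a general action he passed to the bundle of all
metrics. This produces the expected functional on $K$-theory, but does not
decide whether $\tau$ itself extends. Connes and Moscovici \cite{CM} proved
the Novikov conjecture for hyperbolic groups by extending group cocycles,
and Piazza and Posthuma \cite{PP} used the same method for Lie groups with
the rapid decay property. Smooth subalgebras have been constructed for
tempered actions \cite{ENN,Schweitzer2} and for Lie groupoids \cite{LMN}.
Gromov observed that some cohomology classes of $\ZZ^2\rtimes\ZZ$ grow
exponentially \cite{GromovAI,JOR}, which rules out the usual algebras of
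rapidly decreasing functions. We know of no earlier criterion for the
existence of an extension to \emph{some} smooth subalgebra.

Our main result, Theorem \ref{Theorem.entropy}, is such a criterion. If $H$
is a finitely generated group of polynomial growth, then
\begin{equation*}
 \tau\text{ extends to a smooth subalgebra}
 \quad\Longleftrightarrow\quad
 \htop(f)=0\ \text{ for all } f\in H .
\end{equation*}
The implication from left to right holds for every finitely generated
group, and it assumes nothing about how the algebra is constructed. The
implication from right to left allows derivatives that grow exponentially,
as they do at any hyperbolic fixed point.

The obstruction cannot in general be avoided by changing the cocycle. If
some $f\in H$ has a transverse homoclinic point, then every continuous cyclic
cocycle on every smooth subalgebra vanishes on the Bott class of $M$
(Theorem \ref{Theorem.horseshoe}). Hence, for a diffeomorphism of a surface,
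the Bott class can be detected in this way exactly when the entropy is zero.
We also obtain $K$-homology classes of $C(M)\rtimes\ZZ$ without finitely
summable representatives. Earlier examples of that phenomenon came from
higher rank lattices \cite{Puschnigg} and from infinite direct sums
\cite{GM}; a different link between entropy and operator ideals is due to
Voiculescu \cite{Voiculescu}. For the groups $\ZZ^d\rtimes\ZZ$, we show that
the method of \cite{CM} reaches all cohomology classes only when the group
is virtually nilpotent (Theorem \ref{Theorem.lattice}).

For connected groups the outcome is the opposite one. A hyperbolic matrix
has positive entropy on the torus, which is dual to the lattice, but zero
entropy on the compactified vector space. We thus obtain the algebras that
were missing in \cite{Nistor} for all bundles $V\rtimes\RR^k$, together with
a cyclic formula for the Chern character of the index (Theorem
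\ref{Theorem.index}). The fibers need not be unimodular, of type I, or
isomorphic to one another.

The paper is organized as follows. Section \ref{S.smooth} contains the
definitions and the one property of smooth subalgebras on which the
negative results rest: powers of a contraction grow subexponentially. In
Section \ref{S.positive} we show that positive entropy makes $\tau$ grow
exponentially on such powers. The estimate is a weighted form of an
inequality of Przytycki \cite{Przytycki}. In Section \ref{S.zero} we
construct the algebras in the case of zero entropy. There we combine
Yomdin's theory \cite{Yomdin,GromovY}, used much as in \cite{Kozlovski},
with a norm on one-forms suggested by Connes' $n$-traces \cite{ConnesTFC}.
Section \ref{S.higher} treats cocycles of arbitrary degree, and Section
\ref{S.index} treats bundles of solvable Lie groups.

Three cases remain open. We do not treat solvable Lie groups that are not
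of the form $V\rtimes\RR^k$. We do not give a sufficient condition for
groups of exponential growth. In dimension at least three, we do not know
whether positive entropy alone, without a homoclinic point, gives the
conclusion of Theorem \ref{Theorem.horseshoe}.

All manifolds and actions in this paper are of class $\CI$, and all crossed
products are reduced.

\section{Smooth subalgebras\label{S.smooth}}

Let $M$ be a compact oriented manifold of dimension $d\ge1$, without
boundary unless we say otherwise. We embed $M$ in some $\RR^K$, give it the
induced metric, and denote the coordinate functions by $u_1,\dots,u_K$. For
$I=(i_1<\dots<i_j)$ we write $du_I=du_{i_1}\wedge\dots\wedge du_{i_j}$.

Let $H$ be a finitely generated group or $\RR^k$, acting on $M$ by
orientation preserving diffeomorphisms. We write $|h|$ for the word length
or the Euclidean norm, and we put $\alpha_h=(h^{-1})^*$. The space
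$\cA_0=\CIc(H\times M)$ is a dense subalgebra of $C(M)\rtimes H$, with
product
\begin{equation*}
 (ab)(h)=\int_H a(g)\,\alpha_g\big(b(g^{-1}h)\big)\,dg .
\end{equation*}
The same formula multiplies functions on $H$ with values in differential
forms. With this product, Equation \eqref{eq.tau} defines a cyclic cocycle
on $\cA_0$. If $H$ is discrete, then $\CI(M)\subset\cA_0$, and each $f\in H$
gives a unitary $U_f\in\cA_0$ with $U_f^{-1}aU_f=a\circ f$.

A \emph{smooth subalgebra} of a $C^*$-algebra $C$ is a dense subalgebra
$\cA$, with a Fr\'echet algebra topology for which the inclusion is
continuous, such that an element of $\cA$ that is invertible in $C$ is
invertible in $\cA$. Units are adjoined if necessary. When $C$ is
$C(M)\rtimes H$, a group $C^*$-algebra, or the $C^*$-algebra of a bundle of
groups, we also require that $\cA$ contain the compactly supported smooth
kernels.

The invertible elements of $\cA$ form an open set, so inversion is
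continuous and $\cA$ is closed under holomorphic functional calculus. The
algebras $M_l(\cA)$ are again smooth \cite{Schweitzer1}, and
$K_*(\cA)=K_*(C)$. Thus every continuous cyclic cocycle $\varphi$ on $\cA$
defines a functional $\langle\varphi,\cdot\,\rangle$ on $K_*(C)$
\cite{ConnesNCG}.

We say that a sequence $(x_n)$ in a Fr\'echet space is \emph{slow} if
$\limsup p(x_n)^{1/n}\le1$ for every continuous seminorm $p$. Continuous
multilinear maps take slow sequences to slow sequences. In particular, the
slow sequences in $\cA$ form an algebra.

\begin{lemma}\label{Lemma.slow}
Let $\cA$ be a smooth subalgebra of a unital $C^*$-algebra.

(i) If $a\in M_l(\cA)$ has $C^*$-norm at most $1$, then the entries of $a^n$
are slow.

(ii) Suppose that $H$ is discrete and $\cA\subset C(M)\rtimes H$. Then the
inclusion $\CI(M)\to\cA$ is continuous. If $f\in H$, $b\in\CI(M)$, and
$B\in M_l(\CI(M))$ satisfies $\sup\|B\|\le1$, then $b\circ f^n$ and the
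entries of $(B\circ f^{n-1})\cdots(B\circ f)B$ are slow.
\end{lemma}

\begin{proof}
The function $z\mapsto(1-za)^{-1}$ is holomorphic for $|z|<1$, with values
in $M_l(\cA)$. Cauchy's estimates give (i). The continuity in (ii) follows
from the closed graph theorem. The two sequences in (ii) are
$U_f^{-n}bU_f^n$ and $U_f^{-n}(U_fB)^n$, so they are slow by (i).
\end{proof}

\section{Actions of positive entropy\label{S.positive}}

Let $f$ be a diffeomorphism of $M$, and let $P_x$ be the orthogonal
projection of $\RR^K$ onto $T_xM$. For a fixed $k$, put
\begin{equation*}
 T_n(x)=\Lambda^k\big(Df^n(x)P_x\big)\in\operatorname{End}(\Lambda^k\RR^K),
 \qquad\text{so that}\quad T_{n+j}(x)=T_j(f^nx)T_n(x).
\end{equation*}
We use the Hilbert--Schmidt norm for these matrices. The functions
$\|T_n\|$ are then smooth and positive.

\begin{lemma}\label{Lemma.growth}
If $\htop(f)>0$, then there are $k$ and $L$ such that
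\begin{equation*}
 J_m:=\int_M\frac{\|T_{mL}(y)\|^2}{\prod_{j=0}^{m-1}\|T_L(f^{jL}y)\|}\,dy
\end{equation*}
grows exponentially with $m$.
\end{lemma}

\begin{proof}
Choose an ergodic measure $\mu$ of entropy $h>0$. By Ruelle's inequality it
has a positive Lyapunov exponent. Let $k$ be the number of positive
exponents, counted with multiplicity, and let $\lambda$ be their sum. Let
$E^u\oplus E^{cs}$ be the Oseledets splitting into positive and non-positive
exponents, with projections $P^u$ and $P^{cs}$. Fix $\epsilon>0$ with
$(7d+4)\epsilon<h$. By the subadditive ergodic theorem, we can choose $L$
with $\int\log\|T_L\|\,d\mu\le L(\lambda+\epsilon)$.

We write $x_i=f^ix$ and $n=mL$. There are $\rho>0$ and a set $G$ of positive
measure such that the following hold for all $x\in G$ and all $n$ beyond
some bound independent of $x$.
\begin{enumerate}
\item[(a)] For $0\le i\le i+j\le n$, the norms of $Df^j|E^{cs}(x_i)$,
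$Df^{-j}|E^u(x_{i+j})$, $P^u(x_i)$, and $P^{cs}(x_i)$ are at most
$e^{\epsilon n}$. Moreover, $\|T_j(x_i)\|\le e^{j\lambda+\epsilon n}$ and
$\|T_n(x)\|\ge e^{(\lambda-\epsilon)n}$.
\item[(b)] $\prod_{j<m}\|T_L(x_{jL})\|\le e^{(\lambda+2\epsilon)n}$.
\item[(c)] The Bowen ball $\{y:\operatorname{dist}(f^iy,x_i)\le\rho,\
0\le i\le n\}$ has $\mu$-measure at most $e^{-(h-\epsilon)n}$.
\end{enumerate}
Indeed, (a) holds almost everywhere for large $n$ by the Oseledets theorem
with tempered constants \cite{BP}. Property (b) holds on a set of positive
measure by Birkhoff's theorem for $f^L$. Property (c) is the Brin--Katok
formula \cite{BK}.

Put $r=e^{-4\epsilon n}$ and
$\Omega_x=\{y:\operatorname{dist}(f^iy,x_i)\le r,\ 0\le i\le n\}$. In what
follows $n$ is large, and the positive constants $c$ and $C$ are independent
of $n$ and of $x\in G$.

Let $y\in\Omega_x$. Then $\|T_1(f^iy)-T_1(x_i)\|\le Cr$. Expanding the
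product that defines $T_n(y)$ and using (a), we obtain
\begin{equation*}
 \|T_n(y)-T_n(x)\|\le\sum_{l\ge1}\binom nl(Cr)^l
 e^{n\lambda+(l+1)\epsilon n}\le\tfrac12\,e^{(\lambda-\epsilon)n}.
\end{equation*}
The product in (b) changes by a factor at most $(1+Cr)^m\le2$ when $x$ is
replaced by $y$. Therefore
\begin{equation}\label{eq.ratio}
 \|T_n(y)\|\ge\tfrac14\,e^{-3\epsilon n}\prod_{j<m}\|T_L(f^{jL}y)\|,
 \qquad y\in\Omega_x .
\end{equation}

Next we bound the integral of $\|T_n\|$ over $\Omega_x$ from below. In
exponential charts at $x_i$ and $x_{i+1}$, the map $f$ has the form
$v\mapsto Df(x_i)v+N_i(v)$. Here $N_i(0)=0$, and $N_i$ has Lipschitz
constant at most $Cr$ on the ball of radius $r$. Put
$A^{i,j}=Df^{i-j}(x_j)$. Given $a\in E^u(x_n)$ and $b\in E^{cs}(x_0)$ of norm
at most $e^{-6\epsilon n}$, consider the equations
\begin{equation*}
 v_i=A^{i,n}a+A^{i,0}b+\sum_{j=0}^{i-1}A^{i,j+1}P^{cs}N_j(v_j)
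 -\sum_{j=i}^{n-1}A^{i,j+1}P^{u}N_j(v_j),\qquad 0\le i\le n .
\end{equation*}
By (a), the first two terms have total norm at most $r/2$. On the set
$\max|v_i|\le r$, the two sums have Lipschitz constant at most
$Cne^{2\epsilon n}r\le1/2$. Hence there is a solution in this set. It is an
orbit of $f$, and it satisfies $P^uv_n=a$ and $P^{cs}v_0=b$.

It follows that the image of $\Omega_x$ under the map
\begin{equation*}
 y\longmapsto\big(P^u\exp_{x_n}^{-1}f^ny,\ P^{cs}\exp_{x_0}^{-1}y\big)
 \in E^u(x_n)\times E^{cs}(x_0)
\end{equation*}
has volume at least $ce^{-6d\epsilon n}$. The Jacobian of this map is at
most $Ce^{d\epsilon n}\|T_n(y)\|$, so
\begin{equation}\label{eq.local}
 \int_{\Omega_x}\|T_n(y)\|\,dy\ge c\,e^{-7d\epsilon n}.
\end{equation}

By (c), a maximal subset of $G$ that is $\rho$-separated up to time $n$ has
at least $\mu(G)e^{(h-\epsilon)n}$ points. The corresponding sets $\Omega_x$
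are disjoint. Equations \eqref{eq.ratio} and \eqref{eq.local} now give
$J_m\ge c\,e^{(h-(7d+4)\epsilon)n}$.
\end{proof}

\begin{proposition}\label{Prop.positive}
Let $H$ be finitely generated, and suppose that $\htop(f)>0$ for some
$f\in H$. Then the form $\int_Ma^0da^1\wedge\dots\wedge da^d$ on $\CI(M)$
does not extend to a continuous multilinear form on any smooth subalgebra of
$C(M)\rtimes H$.
\end{proposition}

\begin{proof}
Take $k$ and $L$ from Lemma \ref{Lemma.growth}, and let $n=mL$. Put
$B=T_L/\|T_L\|$ and
\begin{equation*}
 B_m=(B\circ f^{(m-1)L})\cdots(B\circ f^L)B
 =\frac{T_n}{\prod_{j<m}\|T_L\circ f^{jL}\|}\,.
\end{equation*}
For $|I|=|I'|=k$ we have $(f^n)^*du_I\wedge*du_{I'}=(T_n)_{II'}\vol$, where
$*$ is the Hodge operator. Write $*du_{I'}=\sum_Jc_{I'J}\,du_J$ with
$c_{I'J}\in\CI(M)$. Then
\begin{equation*}
 J_m=\sum_{I,I',J}\int_M(B_m)_{II'}\,c_{I'J}\;
 d(u_{i_1}\circ f^n)\wedge\dots\wedge d(u_{i_k}\circ f^n)\wedge du_J .
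\end{equation*}
The number of terms does not depend on $m$. By Lemma \ref{Lemma.slow},
applied to $f^L$, every function occurring in this formula is slow in every
smooth subalgebra. If the form had a continuous extension, then $J_m$ would
be slow, contrary to Lemma \ref{Lemma.growth}.
\end{proof}

\section{Actions of zero entropy\label{S.zero}}

\noindent{\bf Assumption.}\ {\em In this section, $H$ is either $\RR^k$ or a
finitely generated virtually nilpotent group, and every element of $H$ has
zero entropy. We allow $M$ to have a boundary, and then we require $d\ge2$.
The letter $Z$ stands for $M$ or $\pa M$, and $j=\dim Z$.}

\medskip
We need the following familiar property of nilpotent groups.

\begin{lemma}\label{Lemma.gen}
If $H$ is discrete, there are $f_1,\dots,f_m\in H$ and $C>0$ such that every
$h\in H$ can be written as $f_1^{n_1}\cdots f_m^{n_m}$ with $|n_i|\le C|h|$.
\end{lemma}

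\begin{proof}
We may assume that $H$ is nilpotent of class $c$, and argue by induction on
$c$. Let $R=|h|+1$. Modulo the last non-trivial term of the lower central
series, $h$ has the required form. The remaining factor has length $O(R)$.
By \cite{Bass}, it is a product of powers $z^N$, where $z$ runs through the
$c$-fold commutators of the generators and $N=O(R^c)$. Write
$N=\sum_{i<c}n_iR^i$ with $n_i=O(R)$. The $c$-fold commutator is
multiplicative in each argument, so $z^{n_iR^i}$ is a commutator of powers of
generators with exponents $O(R)$.
\end{proof}

We shall use the Yomdin--Gromov lemma \cite{Yomdin,GromovY} in the following
form. {\em For all $r,j,K$ there is a constant $c_0$ with this property. If
$g:[0,1]^j\to\RR^K$ is $C^r$ and $\|D^rg\|\le Q$, where $Q\ge1$, then the
preimage of the unit ball under $g$ is covered by the images of at most
$c_0Q^{j/r}$ maps $\psi:[0,1]^j\to[0,1]^j$ such that $\|D^s\psi\|\le1$ and
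$\|D^s(g\circ\psi)\|\le1$ for $1\le s\le r$.}

\begin{lemma}\label{Lemma.volume}
Let $v(R)$ be the supremum of $1$ and of the integrals
\begin{equation*}
 \int_Z\big|h_1^*du_{i_1}\wedge\dots\wedge h_j^*du_{i_j}\big|,
 \qquad |h_1|,\dots,|h_j|\le R,
\end{equation*}
over both choices of $Z$ and all indices. Then $\log v(R)=o(R)$.
\end{lemma}

\begin{proof}
Every element of $\RR^k$ differs from an element of $\ZZ^k$ by an element of
a fixed compact set, so we may assume that $H$ is discrete. Extend the maps
$f_i^{\pm1}$ of Lemma \ref{Lemma.gen} to compactly supported smooth maps of
$\RR^K$. Let $Q\ge1$ be a common Lipschitz constant for the extensions.

Fix integers $r$ and $L$. Write each of
$h_1,h_2h_1^{-1},\dots,h_jh_{j-1}^{-1}$ as in Lemma \ref{Lemma.gen}. This
gives $mj$ powers with exponents at most $CR$ in absolute value. Cut them
into blocks of length at most $L$. We obtain maps $F_1,\dots,F_N$, with
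$N\le mj(CR/L+1)$, such that every $h_l$ occurs among the compositions
$G_i=F_i\cdots F_1$, $0\le i\le N$.

Let $\epsilon>0$. Each $f_i^{\pm1}$ has zero entropy. Hence, for each of the
$mj$ powers, $M$ has a cover by $e^{o(R)}$ sets whose images under all the
intermediate iterates have diameter at most $\epsilon$. Pulling these covers
back and intersecting them, we cover $M$ by $e^{o(R)}$ sets $W$ such that
$\operatorname{diam}G_i(W)\le\epsilon$ for all $i$.

Fix such a set $W$ and a point $x\in W$. We construct inductively families
of maps $\sigma:[0,1]^j\to Z$ that cover $W\cap Z$ and satisfy, at stage
$i$,
\begin{equation*}
 \|D^s(G_i\sigma)\|\le\epsilon\quad(1\le s\le r),\qquad
 \|D(G_l\sigma)\|\le\epsilon\quad(l\le i).
\end{equation*}
At stage $0$ we use a fixed finite family of small charts. Given $\sigma$ at
stage $i$, put $g=\epsilon^{-1}(F_{i+1}G_i\sigma-G_{i+1}x)$. The chain rule
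gives $\|D^rg\|\le Q^L+C_{r,L}\,\epsilon$. This is at most $2Q^L$ if
$\epsilon$ is small enough in terms of $r$ and $L$. The Yomdin--Gromov lemma
then replaces $\sigma$ by at most $c_0(2Q^L)^{j/r}$ maps $\sigma\circ\psi$
with the properties required at stage $i+1$.

At stage $N$, the integral in the statement is at most $\epsilon^j$ over the
image of each $\sigma$. Consequently,
\begin{equation*}
 \limsup_{R\to\infty}\frac{\log v(R)}{R}\le
 \max_j\ mjC\Big(\frac{\log(2^{j/r}c_0)}{L}+\frac jr\log Q\Big).
\end{equation*}
Now let $L\to\infty$, and then let $r\to\infty$.
\end{proof}

By Lemma \ref{Lemma.volume}, there is a concave increasing function
$\omega(R)=o(R)$ on $[0,\infty)$ such that $e^{\omega(R)}\ge(1+R)v(R)$. The
weight $w(h)=e^{\omega(|h|)}$ is symmetric and submultiplicative.

Let $\cE$ be the space of integrable one-forms on the disjoint union of $M$
and $\pa M$ that can be written as
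\begin{equation}\label{eq.E}
 \xi=\sum_{\nu=1}^\infty x_\nu\,h_\nu^*du_{i_\nu},\qquad x_\nu\in C(M),\quad
 \sum_\nu w(h_\nu)\|x_\nu\|_\infty<\infty .
\end{equation}
We let $\|\xi\|_\cE$ be the infimum of the last sum over all such
representations. On $Z$ we have $|\xi|\le C\sum_{|I|=j-1}|\xi\wedge du_I|$,
and hence $\|h^*du_i\|_{L^1(Z)}\le Cw(h)$. Thus the series \eqref{eq.E}
converges in $L^1$, and $\cE$ is a Banach space continuously included in
$L^1$. The definitions give
\begin{equation}\label{eq.E.est}
 \|x\xi\|_\cE\le\|x\|_\infty\|\xi\|_\cE,\quad
 \|\alpha_h\xi\|_\cE\le w(h)\|\xi\|_\cE,\quad
 \int_Z|\xi_1\wedge\dots\wedge\xi_j|\le\prod_{i=1}^j\|\xi_i\|_\cE .
\end{equation}
Also, $\|da\|_\cE\le C\|a\|_{C^1}$ for $a\in\CI(M)$.

Let $\cD$ be the completion of $\CI(M)$ in the norm
$\|a\|_\cD=\|a\|_\infty+\|da\|_\cE$. The operator $d$ is closable from $C(M)$
to $L^1$, so $\cD$ is a Banach subalgebra of $C(M)$. The group $H$ acts
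strongly continuously on $\cD$, with $\|\alpha_h\|\le w(h)$. We define
\begin{equation*}
 \cA=\big\{a\in C(H,\cD):\ N_p(a):=\sup_hw(h)^p\|a(h)\|_\cD<\infty\
 \text{ for all }p\ge0\big\}.
\end{equation*}
Since $w(h)\ge1+|h|$ and $H$ has polynomial growth, some negative power of
$w$ is integrable. It follows that $\cA$ is a Fr\'echet algebra, continuously
included in $C(M)\rtimes H$. The subalgebra $\cA_0$ is dense in it.

\begin{proposition}\label{Prop.zero}
The algebra $\cA$ is a smooth subalgebra of $C(M)\rtimes H$. Let $\eta$ be a
smooth form on $M$. Let each of $\delta_1,\dots,\delta_q$ be either $d$ or,
if $H=\RR^k$, multiplication by a linear function of $h$. Then
\begin{equation*}
 (a^0,\dots,a^q)\longmapsto
 \int_Z\eta\wedge(a^0\,\delta_1a^1\cdots\delta_qa^q)(e)
\end{equation*}
is continuous on $\cA$. The same is true if $a^0$ is omitted.
\end{proposition}

\begin{proof}
The expression is an integral over $h_0\cdots h_q=e$, in which the $i$th
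factor is translated by $h_0\cdots h_{i-1}$. The form $\eta$ is a
combination of the $du_I$ with smooth coefficients. By \eqref{eq.E.est}, the
integrand is at most $C\prod_iw(h_i)^{q+1}\|a^i(h_i)\|_\cD$. This proves the
continuity.

For the spectral invariance we adapt arguments of \cite{Hulanicki,FGL}. Let
$c\in\cA$ have $C^*$-norm $\|c\|<1$. Put
$\|x\|_p=\int w(h)^p\|x(h)\|_\infty\,dh$ and
$r_p=\lim\|c^n\|_p^{1/n}$.

We first claim that $r_p=r_0$. The weights
$w_l(h)=\exp\min\{|h|/l,\ p\,\omega(|h|)\}$ are submultiplicative, because
they come from concave functions. They are equivalent to $w^p$, because
$\omega(R)=o(R)$. They decrease to $1$ as $l\to\infty$. Hence, for each $n$,
\begin{equation*}
 r_p^n\le\int w_l(h)\|c^n(h)\|_\infty\,dh\longrightarrow\|c^n\|_0 ,
\end{equation*}
and the claim follows.

Next we claim that $r_0\le\|c\|$. The Cauchy--Schwarz inequality in the
regular representations, applied to $c\cdot c^{n-2}\cdot c$, gives
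$\sup_h\|c^n(h)\|_\infty\le C\|c\|^{n-2}$. Let $\kappa$ be the degree of
growth of $H$. Splitting the integral at $|h|=R$, we obtain
\begin{equation*}
 \|c^n\|_0\le C(1+R)^\kappa\|c\|^{n-2}+(1+R)^{-1}\|c^n\|_1 .
\end{equation*}
Taking $1+R=t^n$ with $t>1$ gives $r_0\le\max\{t^\kappa\|c\|,\ r_0/t\}$.
Thus $r_0\le t^\kappa\|c\|$ for every $t>1$, which proves the second claim.

Finally, the Leibniz rule $d(c^n)=\sum_ic^i(dc)c^{n-1-i}$ and
\eqref{eq.E.est} give
\begin{equation*}
 N_p(c^n)\le2N_p(c)\sum_{i=0}^{n-1}\|c^i\|_{p+1}\,\|c^{n-1-i}\|_{p+1},
\end{equation*}
where the norm of $c^0$ is read as $1$. Since $r_{p+1}<1$, the series
$\sum_{n\ge1}c^n$ converges in $\cA$.

Now let $a\in\cA$, and suppose that $1-a$ is invertible in the unitized
$C^*$-algebra. By density, there is $b\in\cA$ such that $(1-b)(1-a)$ and
$(1-a)(1-b)$ both have the form $1-c$ with $\|c\|<1$. Hence $1-a$ is
invertible in the unitization of $\cA$.
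\end{proof}

We now drop the standing assumption of this section and collect the results.
Recall that, by Gromov's theorem, a finitely generated group has polynomial
growth exactly when it is virtually nilpotent.

\begin{theorem}\label{Theorem.entropy}
Let $H$ be a finitely generated group of polynomial growth, acting on a
closed oriented manifold $M$ by orientation preserving diffeomorphisms. The
transverse fundamental cocycle $\tau$ extends to a continuous cyclic cocycle
on some smooth subalgebra of $C(M)\rtimes H$ if, and only if, $\htop(f)=0$
for every $f\in H$.
\end{theorem}

\begin{proof}
The condition is necessary by Proposition \ref{Prop.positive}. If it holds,
then $\tau$ extends to the algebra $\cA$ of Proposition \ref{Prop.zero}. The
extension is a cyclic cocycle because $\cA_0$ is dense in $\cA$.
\end{proof}

\section{Cocycles of arbitrary degree\label{S.higher}}

A cocycle that does not extend may still be equivalent, in periodic cyclic
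cohomology, to one that does. To exclude this possibility we use $K$-theory.
Assume that $M$ is connected. Let $\beta\in K^d(M)$ be the image of the Bott
generator of an oriented open ball in $M$. Then
$\langle\tau,\beta\rangle\ne0$. We denote the image of $\beta$ in
$K_d(C(M)\rtimes H)$ by the same letter.

\begin{theorem}\label{Theorem.horseshoe}
Let $H$ be any finitely generated group acting on $M$ as above. Suppose that
some $f\in H$ has a hyperbolic periodic point with a transverse homoclinic
point. Then $\langle\varphi,\beta\rangle=0$ for every continuous cyclic
cocycle $\varphi$ on every smooth subalgebra of $C(M)\rtimes H$.
\end{theorem}

\begin{proof}
We shall represent exponentially large multiples of $\beta$ by slow
sequences.

By the Birkhoff--Smale theorem \cite{KH}, some iterate $F$ of $f$ has a
hyperbolic set $\Sigma$ on which it is conjugate to the full shift on
$\{0,1\}^\ZZ$. Moreover, $\Sigma=\bigcap_{j\in\ZZ}F^{-j}N$ for a compact
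neighborhood $N$ of $\Sigma$. Since $\Sigma$ is totally disconnected, we can
orient its unstable bundle $E^u$. Let $\sigma(x)=\pm1$ be the sign of
$DF:E^u(x)\to E^u(Fx)$. It is a locally constant function on $\Sigma$.

Let $p\in\Sigma$ be the fixed point given by the zero sequence. Choose
coordinates $(\xi,\zeta)$, bounded by $1$, on a neighborhood $O\subset N$ of
$p$, in which the local unstable and stable manifolds of $p$ are
$\{\zeta=0\}$ and $\{\xi=0\}$. We take $O$ so small that the backward orbits
of $\{\zeta=0\}$ and the forward orbits of $\{\xi=0\}$ stay in $N$. We may
also assume that $d\xi|E^u$ and $d\zeta|E^s$ are as close as we wish to
their values at $p$ on $\Sigma\cap O$.

Choose smooth functions $\chi_+,\chi_-,\psi:M\to[-1,1]$, with
$\supp\chi_\pm\subset N$ and $\supp\psi\subset O$, that are locally constant
on an open neighborhood $N_0$ of $\Sigma$. On $N_0$ we require that
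$\chi_+=1$, that $\chi_-=\pm1$ extend $\sigma$, and that $\psi$ take only the
values $0$ and $1$, with $\psi(p)=1$. Put
\begin{gather*}
 \Pi_n^\pm=\frac12\Big(\prod_{j<n}\chi_+\circ F^j\pm
 \prod_{j<n}\chi_-\circ F^j\Big),\qquad
 c_n^\pm=\psi\cdot\Pi_n^\pm\cdot(\psi\circ F^n),\\
 \Psi_n=(\xi\circ F^n,\zeta):O\cap F^{-n}O\longrightarrow\RR^d .
\end{gather*}
The functions $c_n^\pm$ are supported in the compact set $K_n$ of points
$x\in\supp\psi$ such that $F^nx\in\supp\psi$ and $F^jx\in N$ for
$0\le j\le n$.

We claim that there is $\delta\in(0,1)$, independent of $n$, such that
$x\in K_n$ and $|\Psi_n(x)|\le\delta$ imply $F^jx\in N_0$ for $0\le j\le n$.
If not, there are points $x_l\in K_{n_l}$ with $\Psi_{n_l}(x_l)\to0$ and
iterates $F^{j_l}x_l\to y\notin N_0$, where $0\le j_l\le n_l$. After passing
to a subsequence, $j_l$ tends to infinity or is constant. In the first case
the backward orbit of $y$ stays in $N$. In the second case it stays in $N$
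until it meets $\{\zeta=0\}$, and hence forever. The same argument, applied
to $n_l-j_l$, shows that the forward orbit of $y$ stays in $N$. Thus
$y\in\Sigma$, a contradiction.

Let $D\subset\RR^d$ be the open ball of radius $\delta$. By the claim,
$c_n^\pm$ takes only the values $0$ and $1$ on $\Psi_n^{-1}(D)$. Hence
\begin{equation*}
 \iota_n^\pm:\CIc(D)\longrightarrow\CI(M),\qquad
 \iota_n^\pm(g)=c_n^\pm\cdot(g\circ\Psi_n),
\end{equation*}
is an algebra morphism. It is the pull-back by the proper map
$\Psi_n:W_n^\pm\to D$, where $W_n^\pm$ is the open subset of
$\Psi_n^{-1}(D)$ on which $c_n^\pm=1$.

We compute the degree of this map. The zeros of $\Psi_n$ in
$W_n^+\cup W_n^-$ are the points $x\in\Sigma$ with $\zeta(x)=0$,
$\xi(F^nx)=0$, and $\psi(x)=\psi(F^nx)=1$. For a suitable $j_0$ independent
of $n$, they include all sequences that vanish outside $[j_0,n-j_0]$. So
there are at least $2^{n-2j_0}$ of them. At such a zero, $d\zeta$ vanishes
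on $E^u(x)$ and $d(\xi\circ F^n)$ vanishes on $E^s(x)$. The zero is
therefore non-degenerate, and its sign is $\prod_{j<n}\sigma(F^jx)$ up to a
fixed factor $\pm1$. This sign is constant on the zeros in $W_n^+$, and also
on those in $W_n^-$. Consequently, one of the two degrees
$\deg_n^\pm$ has absolute value at least $2^{n-2j_0-1}$.

The Bott class $b$ of $D$ can be supported in an arbitrarily small ball
around $0$. It follows that $(\iota_n^\pm)_*b=\deg_n^\pm\cdot\beta$.

Now let $\cA$ be a smooth subalgebra. Expand $g\in\CIc(D)$ in a Fourier
series on $[-\pi,\pi]^d$. We obtain
\begin{equation*}
 \iota_n^\pm(g)=\sum_{\nu,\nu'}\widehat g(\nu,\nu')\,
 (\psi e^{i\nu'\cdot\zeta})\;\Pi_n^\pm\;
 U_F^{-n}(\psi e^{i\nu\cdot\xi})U_F^n .
\end{equation*}
By Lemma \ref{Lemma.slow}, the sequences $\Pi_n^\pm$ and $U_F^{\pm n}$ are
slow, and the seminorms of the other two factors are polynomially bounded in
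$\nu$ and $\nu'$. Hence $\iota_n^\pm(g)$ is slow in $\cA$.

Represent $b$ by a fixed idempotent or invertible matrix over the
unitization of $\CIc(D)$. Then $\langle\varphi,(\iota_n^\pm)_*b\rangle$ is a
fixed finite linear combination of values of $\varphi$ on slow sequences.
Thus $\deg_n^\pm\cdot\langle\varphi,\beta\rangle$ is slow for both signs,
which forces $\langle\varphi,\beta\rangle=0$.
\end{proof}

\begin{corollary}\label{Cor.surface}
Let a finitely generated group $H$ of polynomial growth act on a closed
connected oriented surface $M$, preserving the orientation. Some continuous
cyclic cocycle on some smooth subalgebra of $C(M)\rtimes H$ pairs
non-trivially with $\beta$ if, and only if, every element of $H$ has zero
entropy.
\end{corollary}

\begin{proof}
A surface diffeomorphism of positive entropy has a transverse homoclinic
point \cite{Katok}. Apply Theorems \ref{Theorem.entropy} and
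\ref{Theorem.horseshoe}.
\end{proof}

\begin{corollary}\label{Cor.summable}
Let $f$ be an orientation preserving diffeomorphism of a closed connected
oriented manifold $M$, with a transverse homoclinic point. Then
$C(M)\rtimes_f\ZZ$ has a $K$-homology class that is not represented by any
Fredholm module that is finitely summable on $\cA_0$.
\end{corollary}

\begin{proof}
The integral over $M$ of the Chern character is invariant under $f^*$ and is
non-zero on $\beta$. By the Pimsner--Voiculescu sequence, $\beta$ has
infinite order in the finitely generated group $K_d(C(M)\rtimes\ZZ)$. By the
universal coefficient theorem, some $K$-homology class pairs non-trivially
with $\beta$. Suppose that a Fredholm module $(\pi,\mathsf F)$, $p$-summable
on $\cA_0$, represents this class. Then
$\{a:[\mathsf F,\pi(a)]\in\mathcal L^p\}$ is a smooth subalgebra, and the
index pairing is given by a continuous cyclic cocycle on it
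\cite{ConnesNCG}. This contradicts Theorem \ref{Theorem.horseshoe}.
\end{proof}

We turn to group cohomology. A class $c\in H^*(\Gamma;\CC)$ defines a
periodic cyclic cohomology class of $\CC\Gamma$. We call $c$
\emph{extendable} if this periodic class is represented, in some degree, by
the restriction of a continuous cyclic cocycle on a smooth subalgebra of
$C^*_r(\Gamma)$. This is the property on which the method of \cite{CM}
rests. Algebras of infinite matrices, as used there, give nothing more,
since they can be cut down by a projection of rank one.

Let $A\in SL_d(\ZZ)$ and $\Gamma=\ZZ^d\rtimes_A\ZZ$, so that
$H^{d+1}(\Gamma;\CC)=\CC$. A smooth subalgebra of $C^*_r(\Gamma)$ need not
contain all smooth functions on the dual torus, so we argue directly.

\begin{theorem}\label{Theorem.lattice}
The following are equivalent:
(i) $\Gamma$ is virtually nilpotent;
(ii) every class in $H^*(\Gamma;\CC)$ is extendable;
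(iii) a generator of $H^{d+1}(\Gamma;\CC)$ is extendable.
\end{theorem}

\begin{proof}
That (i) implies (ii) is known \cite{CM}, and (ii) implies (iii). Suppose
that $\Gamma$ is not virtually nilpotent. By Kronecker's theorem, $A$ has an
eigenvalue of modulus greater than $1$. Every eigenvalue $\lambda$ with
$|\lambda|\le1$ satisfies $|\lambda^n-2|\ge1$. Hence $|\det(A^n-2)|$ grows
exponentially.

Let $t$ be the generator of $\ZZ$. The formulae $\rho_n(t)=t$ and
$\rho_n(v)=t^nvt^{-n}v^{-2}$, for $v\in\ZZ^d$, define an endomorphism of
$\Gamma$. It multiplies the fundamental class in $H_{d+1}(\Gamma)$ by
$\det(A^n-2)$. By Lemma \ref{Lemma.slow}(i), the sequence $\rho_n(\gamma)$ is
slow in every smooth subalgebra, for each $\gamma\in\Gamma$.

The homology of $\Gamma$ is a natural direct summand of the periodic cyclic
homology of $\CC\Gamma$ \cite{Loday}. Let $z$ be a periodic cycle that
represents the fundamental class. It has finitely many terms in each degree.
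If $\varphi$ is a continuous cyclic cocycle on a smooth subalgebra, then
\begin{equation*}
 \det(A^n-2)\,\langle\varphi,z\rangle=\langle\varphi,(\rho_n)_*z\rangle
\end{equation*}
is slow. Hence $\langle\varphi,z\rangle=0$, and (iii) fails.
\end{proof}

\section{Index formulae for bundles of solvable Lie groups\label{S.index}}

Let $B$ be a closed oriented manifold, and let $V\to B$ be an oriented real
vector bundle of positive rank. Let $X_1,\dots,X_k$ be commuting smooth
endomorphisms of $V$. Their eigenvalues and Jordan types may vary in any way
from point to point. Letting $h\in\RR^k$ act on $V$ by
$\exp(\sum h_lX_l)$, we obtain a bundle
\begin{equation*}
 \GR=V\rtimes\RR^k\longrightarrow B
\end{equation*}
of simply-connected solvable Lie groups. The possible fibers include the
groups $\RR^m\rtimes\RR$ of hyperbolic geometry, the group $\mathrm{Sol}$,
and the Mautner group. The dual of the bundle of Lie algebras is
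$\lgg^*=V^*\times\RR^k$.

We recall the isomorphism $K_*(C^*(\GR))\simeq K^*(\lgg^*)$ of
\cite[Section 3]{Nistor}. Replacing $X_l$ by $sX_l$, for $s\in[0,1]$, gives a
bundle $\GR_{ad}$ over $B\times[0,1]$. The evaluations
\begin{equation*}
 C_0(\lgg^*)\stackrel{e_0}{\longleftarrow}C^*(\GR_{ad})
 \stackrel{e_1}{\longrightarrow}C^*(\GR)
\end{equation*}
both induce isomorphisms in $K$-theory. For $x\in K_*(C^*(\GR))$, we write
$Ch(x)\in H_c^*(\lgg^*)$ for the Chern character of $e_{0*}e_{1*}^{-1}x$.

The Fourier transform along $V$ identifies $C^*(\GR)$ with
$C_0(V^*)\rtimes\RR^k$. Let $d\theta_1,\dots,d\theta_k$ be anticommuting
variables. On functions of $h\in\RR^k$ with values in
$\Omega^*(V^*)\otimes\Lambda^*[d\theta]$, the operator
\begin{equation*}
 \nabla=d+i\sum_lh_l\,d\theta_l
\end{equation*}
is a derivation of square zero for the convolution product. Let $\eta$ be a
closed form on $B$, and put $q=\dim\lgg^*-\deg\eta$, where $\dim\lgg^*$ is
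the dimension of the total space. The pull-back of $\eta$ to $V^*$ is
invariant under $\RR^k$. Hence
\begin{equation}\label{eq.tau.eta}
 \tau_\eta(a^0,\dots,a^q)=\int_{V^*}\eta\wedge
 (a^0\,\nabla a^1\cdots\nabla a^q)(0)
\end{equation}
is a cyclic cocycle on $\CIc(\GR)$. Here the integral is that of the
coefficient of $d\theta_1\cdots d\theta_k$.

\begin{theorem}\label{Theorem.index}
There is a smooth subalgebra $\cA(\GR)\subset C^*(\GR)$ to which all the
cocycles $\tau_\eta$ extend continuously. For $x\in K_q(C^*(\GR))$,
\begin{equation*}
 \langle\tau_\eta,x\rangle=c\int_{\lgg^*}\eta\wedge Ch(x),
\end{equation*}
where $c\ne0$ depends only on the dimensions and on the degree of $\eta$.
\end{theorem}

\begin{proof}
Let $S$ be the bundle of rays in $V^*\oplus\RR$. It is a closed oriented
manifold that contains $V^*$ as a bundle of open hemispheres. Linear maps of
$V^*$ extend smoothly to $S$, and Schwartz functions extend smoothly by
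zero. Let $\RR^k$ act on $M=S\times[0,1]$ through the endomorphisms $sX_l$
at the parameter $s$. Then $C^*(\GR_{ad})$ is an ideal of
$C(M)\rtimes\RR^k$.

Every $h\in\RR^k$ has zero entropy on $M$. Indeed, an ergodic measure is
carried by the recurrent points of a single sphere, on which $h$ acts
through a linear map. A recurrent ray lies in the real part of the sum of
the eigenspaces whose eigenvalues have one given modulus. On the rays of
that subspace, the map is conjugate to an isometry. The variational
principle gives the assertion.

Let $\cA$ be the algebra that Section \ref{S.zero} associates to $M$. Apply
the same construction, with the same weight $w$ and the same functions
$u_i$, to $S\times\{s\}$ for $s=0,1$. This gives smooth subalgebras $\cA^s$
and continuous restriction morphisms $\cA\to\cA^s$. We define
\begin{equation*}
 \cA(\GR)=\cA^1\cap C^*(\GR).
\end{equation*}
This is a closed ideal of $\cA^1$ that contains $\CIc(\GR)$, so it is a
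smooth subalgebra of $C^*(\GR)$. In the same way, $\cA\cap C^*(\GR_{ad})$
and $\cA^0\cap C_0(\lgg^*)$ are smooth subalgebras. By Proposition
\ref{Prop.zero}, Equation \eqref{eq.tau.eta} defines continuous cyclic
cocycles $\tau_\eta^s$ on $\cA^s$. The cocycle $\tau^1_\eta$ extends
$\tau_\eta$.

The same formula, taken in degree $q+1$ and integrated over $M$, defines a
Hochschild cocycle $\varphi$ on $\cA$. It is continuous by Proposition
\ref{Prop.zero}. By Stokes' theorem, the image of $\varphi$ under Connes'
boundary operator is a non-zero multiple of the difference of the pull-backs
of $\tau_\eta^1$ and $\tau_\eta^0$. This identity holds on $\cA_0$, and hence
on $\cA$. Cocycles in the image of the boundary operator pair trivially with
$K$-theory \cite{ConnesNCG}. Therefore
\begin{equation*}
 \langle\tau_\eta^1,e_{1*}y\rangle=\langle\tau_\eta^0,e_{0*}y\rangle,
 \qquad y\in K_q(C^*(\GR_{ad})).
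\end{equation*}

At $s=0$ the action is trivial. The Fourier transform in $h$ turns $\nabla$
into the de Rham differential of $\lgg^*$, and it turns $\tau_\eta^0$ into a
non-zero multiple of $\int_{\lgg^*}\eta\wedge a^0da^1\cdots da^q$. The class
$e_{0*}y$ has a representative obtained by holomorphic functional calculus
from a matrix over the unitization of $\CIc(\lgg)$. Its entries lie, up to
constants, both in $\cA^0$ and in the Schwartz algebra of $\lgg^*$. On this
representative, the pairing is the Chern--Weil integral of
$\eta\wedge Ch(e_{0*}y)$, up to a universal non-zero factor. Taking
$y=e_{1*}^{-1}x$ completes the proof.
\end{proof}

By the Thom isomorphism and Poincar\'e duality on $B$, the numbers
$\langle\tau_\eta,x\rangle$ determine $Ch(x)$. In particular, let $P$ be a
$\GR$-invariant elliptic family as in \cite[Theorem 5]{Nistor}. That theorem
gives $Ch(\ind_a(P))=\pm\pi_*(Ch[\sigma(P)]\,\mathcal T)$, where $\mathcal T$
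is the Todd class and $\pi_*$ is integration along the fibers. Hence, for
even $q$,
\begin{equation*}
 \langle\tau_\eta,\ind_a(P)\rangle=\pm\,c\int_{\lgg^*}\eta\wedge
 \pi_*\big(Ch[\sigma(P)]\,\mathcal T\big).
\end{equation*}
The left-hand side is the absolutely convergent integral
\eqref{eq.tau.eta}, evaluated on any idempotent over the unitization of
$\cA(\GR)$ that represents the index.

\medskip
{\em Observation.} The group $\mathrm{Sol}=\RR^2\rtimes\RR$ is covered by
Theorem \ref{Theorem.index}, while its lattices $\ZZ^2\rtimes_A\ZZ$ are
covered by Theorem \ref{Theorem.lattice}. Thus the fundamental cocycle of a
Lie group can extend to a smooth subalgebra even though the fundamental
class of a cocompact lattice in it is not extendable.

\end{document}
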